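\documentclass[12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsthm,amssymb}

\theoremstyle{definition}
\newtheorem*{problem*}{Problem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Counting Approximations along Arbitrary Sequences]
{Counting Diophantine Approximations along Arbitrary Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For distinct positive integers $n_1,n_2,\ldots$ and almost all $x$, one
expects the number of $k\le N$ with $\|n_kx\|<\psi(k)$ to be asymptotic
to $\Psi(N)=2\sum_{k\le N}\psi(k)$. Since work of Dyer and Harman in
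1986, results valid for all sequences have come from GCD sums, and the
optimal bound on these sums requires
$\Psi(N)\ge\exp((\log N)^{1/2+o(1)})$. We determine the true threshold,
which is $\exp((\frac12+o(1))(\log\log N)^2)$. Above it, the asymptotic
formula holds for every sequence and every $\psi$. Below it, for every
nonincreasing $\psi$ with divergent sum, there is an increasing sequence
for which the number of solutions is $o(\Psi(N))$ almost everywhere. The
proof discards the fractions whose numerator and denominator share
unusually many primes, and controls the others by a weighted GCD sum
inequality that loses only a power of $\log N$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $n_1,n_2,\ldots$ be distinct positive integers, and let
$\psi:\mathbb N\to[0,\frac12]$ have divergent sum. Writing $\|y\|$ for
the distance from $y$ to the nearest integer, put
\[
R(N,x)=\#\{k\le N:\|n_kx\|<\psi(k)\},\qquad
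\Psi(N)=2\sum_{k\le N}\psi(k).
\]
Thus $\Psi(N)$ is the mean of $R(N,x)$ over $x\in\mathbb R/\mathbb Z$. We
say that the \emph{counting formula} holds if $R(N,x)\sim\Psi(N)$ as
$N\to\infty$ for almost all $x$.

Erd\H{o}s \cite{Erdos} and Schmidt \cite{Schmidt} proved the counting
formula for $n_k=k$ and nonincreasing $\psi$, giving a quantitative form
of Khintchine's theorem. In general, divergence alone is not enough. In
the example of Duffin and Schaeffer \cite{DS}, the denominators have so
many fractions in common that $R(N,x)$ stays bounded for almost every
$x$.

Harman \cite{Harman} raised the question of what additional constraint on
$\psi$ gives the counting formula when nothing is known about the
sequence. His formulation also allows inhomogeneous shifts, to which we
return in the last section. Our subject is the homogeneous question.

\begin{problem*}
How fast must $\Psi(N)$ grow for the counting formula to hold for every
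sequence of distinct positive integers?
\end{problem*}

Throughout, $N$ is large, $p$ denotes a prime, $\mu$ is Lebesgue measure
on $\mathbb R/\mathbb Z$, and
\[
\lambda=\lambda(N)=\log\log N.
\]
Constants implied by $O$ and $\ll$ are absolute unless indicated by a
subscript. The letter $c$ denotes a positive absolute constant that may
change from line to line.

The known approach to the problem is through the variance of $R(N,x)$.
This is at most $\Psi(N)$ times the largest eigenvalue of the matrix with
entries $\gcd(n_k,n_l)/\sqrt{n_kn_l}$, and that eigenvalue is controlled,
up to a logarithmic factor \cite{ABS}, by
\[
\Gamma(N)=\sup_{|S|=N}\frac1N\sum_{m,n\in S}\frac{\gcd(m,n)}{\sqrt{mn}}.
\]
Dyer and Harman \cite{DH} proved $\log\Gamma(N)\ll\log N/\log\log N$ and
applied it to metric Diophantine approximation. Aistleitner, Berkes and
Seip \cite{ABS} reduced the bound to $\sqrt{\log N\log\log N}$.
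Bondarenko and Seip \cite{BS1,BS2} found the order of $\log\Gamma(N)$,
and de la Bret\`eche and Tenenbaum \cite{BT} showed that
\[
\Gamma(N)=\exp\Big((2\sqrt2+o(1))
\sqrt{\frac{\log N\log\log\log N}{\log\log N}}\Big).
\]
This gives the counting formula once $\Psi(N)$ exceeds a function of the
same shape, and no further gain is available from $\Gamma(N)$.

More is known about two neighboring questions. If only reduced fractions
are counted, then divergence of the appropriate series suffices for an
asymptotic formula, by the theorem of Koukoulopoulos and Maynard
\cite{KM} and its quantitative form due to Aistleitner, Borda and Hauke
\cite{ABH}. On the existence of infinitely many solutions along an
arbitrary sequence, see the recent paper of Hauke-Treuer and Munsch
\cite{HM}, who use GCD sums supported on rough numbers. For the counting
formula one has to keep almost all of the fractions, and the reduced ones
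may be a vanishing proportion of them.

Our main theorem answers the problem.

\begin{thm}\label{thm:main}
Let $\psi:\mathbb N\to[0,\frac12]$ have divergent sum.
\begin{enumerate}
\item If $\log\Psi(N)\ge\frac12\lambda^2+\lambda^{3/2}\log\lambda$ for
all large $N$, then the counting formula holds for every sequence of
distinct positive integers.
\item If $\psi$ is nonincreasing and
$\log\Psi(N)\le\frac12\lambda^2+A\lambda^{3/2}$ for some constant $A$ and
all large $N$, then the counting formula fails for some increasing
sequence.
\item If $\psi$ is nonincreasing and
$\log\Psi(N)\le\frac12\lambda^2-\lambda^{3/2}\log\lambda$ for all large
$N$, then there is an increasing sequence for which $R(N,x)=o(\Psi(N))$
for almost all $x$.
\end{enumerate}
\end{thm}

Part (1) needs no monotonicity. The function in the next statement has
$\log\Psi(N)=\gamma\lambda^2+O_\psi(\lambda)$, so parts (1) and (2) cover
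every value of $\gamma$.

\begin{cor}
Let $\gamma\ge0$, and let $\psi$ be nonincreasing with
$\psi(k)=k^{-1}\exp(\gamma(\log\log k)^2)$ for large $k$. The counting
formula holds for every sequence of distinct positive integers if and
only if $\gamma>\frac12$.
\end{cor}

The constant $\frac12$ has the following source. If a prime $p$ cancels
in a fraction $a/n$, then the number of members of an $N$-element set
that can serve as denominators of this fraction may grow by a factor of
about $\log N/\log p$. The prime cancels with probability at most $1/p$,
and
\[
\sum_{p\le N}\frac1p\log\frac{\log N}{\log p}\sim\frac12\lambda^2.
\]
In the next section we bound a GCD sum in which each prime is damped by
the corresponding weight. We then remove the fractions in which too much
cancels, and apply this bound to the second moment of what remains.
Finally we construct sets in which all of these factors occur at once.

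\section*{Weighted GCD Sums}

We will estimate the quadratic form in terms of an $\ell^s$ norm with $s$
slightly below $2$. On $N$ points this norm is comparable to the $\ell^2$
norm, and it can be handled one prime at a time, as in the proof of
Bonami's inequality \cite{Bonami}. We start with a single prime.

\begin{lem}\label{lem:one}
Let $0<\kappa\le1$ and $0<g\le\frac12$. Put $s=2/(1+\kappa)$ and
$M=\max(1,2\log\frac{\kappa}{8g})$. For a nonnegative sequence
$(z_i)_{i\in\mathbb Z}$, let $(Gz)_i=\sum_{j\ge0}g^jz_{i-j}$. Then
\[
\|Gz\|_2^2\le\exp\Big(2g^2+\frac{16g^2}{\kappa M}\Big)\|z\|_s^2.
\]
\end{lem}

\begin{proof}
By monotone convergence and scaling, we may assume that $z$ has finite
support and $\|z\|_2=1$. Write $z=z'+z''$, where $z'$ consists of one
largest entry of $z$, and let $\delta=\|z''\|_2^2$. If $\tau$ is a
nontrivial shift, then $\langle z',\tau z'\rangle=0$, so
\[
\langle z,\tau z\rangle=\langle z',\tau z''\rangle+
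\langle z'',\tau z\rangle\le2\sqrt\delta.
\]
Since $\sum_{h\ne0}g^{|h|}\le4g$, it follows that
\[
\|Gz\|_2^2=\frac1{1-g^2}\sum_{i,j}z_iz_jg^{|i-j|}
\le\exp(2g^2+8g\sqrt\delta).
\]

Let $\pi_i=z_i^2$ and $H=\sum_i\pi_i\log(1/\pi_i)$, where the sum is over
the support of $z$. By Jensen's inequality,
\[
\|z\|_s^2=\Big(\sum_i\pi_i\cdot\pi_i^{-\kappa/(1+\kappa)}\Big)^{1+\kappa}
\ge e^{\kappa H}.
\]
It remains to show that $8g\sqrt\delta-\kappa H\le16g^2/(\kappa M)$, and
for this we may assume $\delta>0$. Every $\pi_i$ is at most $1-\delta$,
so $H\ge\delta$. The $\pi_i$ coming from $z''$ have sum $\delta$, so also
$H\ge\delta\log(1/\delta)$. If $\sqrt\delta>8g/\kappa$, the first bound
gives $8g\sqrt\delta-\kappa H<0$. Otherwise the two bounds together give
$H\ge M\delta$, and
$8g\sqrt\delta-\kappa M\delta\le16g^2/(\kappa M)$.
\end{proof}

Define a completely additive function $w$ and a completely multiplicative
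function $g$, both depending on $N$, by
\[
w(p)=\log\frac{\lambda\log N}{\log p},\qquad
g(p)=\frac{e^{-w(p)/2}}{\sqrt p}\qquad(p\le N^2),
\]
and $w(p)=g(p)=0$ for $p>N^2$. As $N$ is large, we have
$\log4\le w(p)\le2\lambda$ for $p\le N^2$.

\begin{lem}\label{lem:gcd}
For any set $S$ of $N$ positive integers and any $z_n\ge0$,
\[
\sum_{m,n\in S}z_mz_n\,g\Big(\frac{mn}{\gcd(m,n)^2}\Big)
\ll(\log N)^{65}\sum_{n\in S}z_n^2.
\]
\end{lem}

\begin{proof}
Let $p\le N^2$, and use Lemma \ref{lem:one} with $\kappa=1/\log N$ and
with $g(p)$ in the role of $g$. We have
\[
g(p)^2=\frac{\kappa\log p}{\lambda p}\le\frac1{4p},\qquad
M\ge\max(1,\log p-3\lambda)\ge\frac{\log p}{4\lambda}.
\]
Hence the constant in that lemma is at most $e^{65/p}$.

For a function $f\ge0$ on $\mathbb N$, let
$(G_pf)(n)=\sum_{p^j\mid n}g(p)^jf(n/p^j)$. We claim that for any set
$\mathcal P$ of primes up to $N^2$, the composition $U$ of the $G_p$ with
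$p\in\mathcal P$ satisfies
\[
\|Uf\|_2^2\le K\|f\|_s^2,\qquad K=\prod_{p\in\mathcal P}e^{65/p}.
\]
For empty $\mathcal P$ this holds because $s\le2$. To add a new prime
$p$, put $f_i(n)=f(p^in)$ for $i\ge0$ and $p\nmid n$, and $f_i(n)=0$ for
$p\mid n$. Then $(Uf)(p^in)=(Uf_i)(n)$ for $p\nmid n$. Lemma
\ref{lem:one}, Minkowski's inequality with exponent $2/s$, and the
induction hypothesis give in turn
\begin{align*}
\|G_pUf\|_2^2
&\le e^{65/p}\sum_{p\nmid n}\Big(\sum_i(Uf_i)(n)^s\Big)^{2/s}\\
&\le e^{65/p}\Big(\sum_i\|Uf_i\|_2^s\Big)^{2/s}
\le e^{65/p}K\|f\|_s^2.
\end{align*}
This proves the claim.

Now let $\mathcal P$ contain all the primes up to $N^2$, so that
$K\ll(\log N)^{65}$, and extend $z$ by zero outside $S$. H\"older's
inequality gives $\|z\|_s^2\le N^\kappa\|z\|_2^2=e\|z\|_2^2$. On the
other hand,
\[
\|Uz\|_2^2=\sum_{m,n\in S}z_mz_n\sum_{m\mid l,\ n\mid l}g(l/m)g(l/n).
\]
Keeping only the term in which $l$ is the least common multiple of $m$
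and $n$, we obtain the lemma.
\end{proof}

\section*{Typical Fractions}

Each solution of $\|nx\|<\rho$ comes from a fraction $a/n$ close to $x$.
The device of restricting $\gcd(a,n)$ before taking the second moment is
due to Schmidt \cite{Schmidt}, who bounded its size. We bound its weight
instead.

\begin{defn}
Let $T\ge0$. A pair of integers $(a,n)$ with $n\ge1$ is
\emph{$T$-typical} if $w(\gcd(a,n))\le T$.
\end{defn}

Let $\nu_p$ be independent random nonnegative integers with
$\PP[\nu_p\ge j]=p^{-j}$, and put
\[
W=\sum_{p\le N^2}w(p)\nu_p.
\]
If $a$ is uniform modulo $n$, then the exponents of the primes in
$\gcd(a,n)$ are independent, and that of $p$ is distributed as the
minimum of $\nu_p$ and the exponent of $p$ in $n$. Hence, for every $n$,
the proportion of residues $a$ for which $(a,n)$ is not $T$-typical is at
most $\PP[W>T]$.

To find the mean of $W$, group the primes into the blocks
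\[
P_i=\{p:e^i<\log p\le e^{i+1}\}\qquad(i\ge-1).
\]
By Mertens' theorem,
\[
\sigma_i=\sum_{p\in P_i}\frac1p=1+O(e^{-i}).
\]
For $p\in P_i$ with $p\le N^2$ we have $w(p)=\lambda-i+O(\log\lambda)$,
and therefore
\[
\EE W=\sum_{p\le N^2}\frac{w(p)}{p-1}
=\frac12\lambda^2+O(\lambda\log\lambda).
\]
The next lemma applies to $W$ and to a similar variable that appears in
our construction.

\begin{lem}\label{lem:tail}
Let $V=\sum_{p\le N^2}a_p\xi_p$, where $0\le a_p\le2\lambda$ and the
$\xi_p$ are independent random nonnegative integers with
$\PP[\xi_p\ge j]\le p^{-j}$. Suppose that
$\EE V=\frac12\lambda^2+O(\lambda\log\lambda)$. Then
$\Var V\ll\lambda^3$, and for $\Delta\ge\frac12\lambda^{3/2}\log\lambda$,
\[
\PP\big[|V-\tfrac12\lambda^2|\ge\Delta\big]
\le2\exp(-c\Delta\lambda^{-3/2}\log\lambda).
\]
\end{lem}

\begin{proof}
Since $e^{1/4}<2$, we have $\EE[\xi_p^2e^{\xi_p/4}]\ll1/p$, which gives
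the bound on the variance. For $|\theta|\le1/(8\lambda)$, the inequality
$e^y\le1+y+y^2e^{|y|}$ shows that
\[
\EE e^{\theta a_p\xi_p}\le
\exp\big(\theta a_p\EE\xi_p+O(\theta^2\lambda^2/p)\big).
\]
Hence $\EE e^{\theta(V-\EE V)}\le\exp(O(\theta^2\lambda^3))$. Take
$\theta=\pm c\lambda^{-3/2}\log\lambda$, with $c$ so small that this last
exponent is at most $|\theta|\Delta/4$. The event in the lemma implies
$|V-\EE V|\ge\Delta/2$, so by Markov's inequality its probability is at
most $2e^{-|\theta|\Delta/4}$.
\end{proof}

We can now bound the mean error in the counting formula.

\begin{lem}\label{lem:mean}
For any distinct $n_1,\ldots,n_N$, any $\psi$, and any $T\ge0$, writing
$\Psi=\Psi(N)$, we have
\[
\int_0^1|R(N,x)-\Psi|\,dx\ll
\Psi\,\PP[W>T]^{1/2}+(\log N)^{33}e^{T/2}\Psi^{1/2}.
\]
\end{lem}

\begin{proof}
Let $S=\{n_1,\ldots,n_N\}$ and $\eta=\PP[W>T]$. For $n=n_k$ put
$\psi_n=\psi(k)$ and $z_n=\sqrt{2\psi_n}$, so that
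$\sum_{n\in S}z_n^2=\Psi$. Let $f_n(x)$ be the number of integers $a$
such that $(a,n)$ is $T$-typical and $|x-a/n|<\psi_n/n$, and let
$F=\sum_{n\in S}f_n$. Then
\begin{equation}\label{eq:first}
F(x)\le R(N,x),\qquad\int_0^1F\ge(1-\eta)\Psi.
\end{equation}

Fix $m,n\in S$, possibly equal, and write $d=\gcd(m,n)$, $m=dm'$ and
$n=dn'$. Let $h(y)$ be the length of the intersection of two intervals of
radii $\psi_m/m$ and $\psi_n/n$ whose centers differ by $y$. The function
$h$ is even, is nonincreasing in $|y|$, and has integral
$4\psi_m\psi_n/(mn)$. We have
\[
\int_0^1f_mf_n=\sum_{a,b}h\Big(\frac am-\frac bn\Big),
\]
summed over $0\le a<m$ and $b\in\mathbb Z$ such that $(a,m)$ and $(b,n)$
are $T$-typical. Without the last restriction, $a/m-b/n$ would run
exactly $d$ times through the multiples of $d/(mn)$. Thus the terms with
$a/m\ne b/n$ contribute at most
\[
d\sum_{j\ne0}h\Big(\frac{jd}{mn}\Big)\le
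mn\int_{\mathbb R}h=4\psi_m\psi_n.
\]

The terms with $a/m=b/n$ contribute at most
\[
dh(0)\le2d\sqrt{\frac{\psi_m\psi_n}{mn}}=\frac{z_mz_n}{\sqrt{m'n'}}.
\]
If there is such a term, then $m'\mid\gcd(a,m)$ and $n'\mid\gcd(b,n)$, so
$w(m'n')\le2T$. When $m'n'\le N^2$ it follows that
\[
\frac1{\sqrt{m'n'}}=e^{w(m'n')/2}g(m'n')\le e^Tg(m'n').
\]
When $m'n'>N^2$ we use $1/\sqrt{m'n'}\le1/N$ instead. Summing over $m$
and $n$, and applying Lemma \ref{lem:gcd} and the inequality
$(\sum z_n)^2\le N\Psi$, we get
\[
\int_0^1F^2\le\Psi^2+O\big((\log N)^{65}e^T\Psi\big).
\]
Together with \eqref{eq:first}, this gives
\[
\int_0^1(F-\Psi)^2\le2\eta\Psi^2+O\big((\log N)^{65}e^T\Psi\big).
\]
Since $\int_0^1|R(N,x)-F(x)|\,dx\le\eta\Psi$, the lemma follows from the
Cauchy--Schwarz inequality.
\end{proof}

\section*{Denominators with Many Common Fractions}

We now construct sets for which the solutions are concentrated on a small
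part of the circle. As in \cite{DS}, the denominators are divisors of a
product of primes. As in \cite{BS2}, the number of prime factors is
controlled separately in each of several blocks. Our blocks are much
longer than those of \cite{BS2}, and they reach up to
$\exp(c\log N/\lambda^2)$.

Let $I$ be the set of integers $i$ with
$\log(2\lambda)\le i\le\lambda-2\log\lambda$, and put
\[
r_i=\Big\lfloor\frac{e^{\lambda-i-1}}{\lambda}\Big\rfloor\qquad(i\in I).
\]
Then $|I|\le\lambda$. For $i\in I$ we have $4\le r_i\le\log N$ and
$\frac12\le\sigma_i\le2$, and all primes of $P_i$ lie between
$(\log N)^2$ and $N$. In particular $|P_i|\ge\frac12(\log N)^2>r_i$.

Let $\xi_p$ be independent, equal to $1$ with probability $1/p$ and to
$0$ otherwise, and put
\[
X=\sum_{i\in I}\log(r_i/4)\sum_{p\in P_i}\xi_p.
\]
Since $\log(r_i/4)=\lambda-i+O(\log\lambda)$, we have
\[
\EE X=\frac12\lambda^2+O(\lambda\log\lambda),\qquad
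\Var X=\Big(\frac13+o(1)\Big)\lambda^3.
\]
Thus Lemma \ref{lem:tail} applies to $X$. Moreover, each summand is at
most $\lambda=o(\sqrt{\Var X})$, so Lindeberg's central limit theorem
shows that for every fixed $t$,
\begin{equation}\label{eq:clt}
\lim_{N\to\infty}\PP\big[X\ge\tfrac12\lambda^2+t\lambda^{3/2}\big]>0.
\end{equation}

\begin{lem}\label{lem:sets}
Let $T\ge0$ and $0<\delta\le\frac12$. There are a set $S$ of $N$ positive
integers and a measurable set $B\subseteq\mathbb R/\mathbb Z$ with
\[
\mu(B)\le(\log N)^2e^{-T}\delta N,
\]
such that for all $n\in S$ and $0\le\rho\le\delta$,
\[
\mu\big(\{x:\|nx\|<\rho\}\setminus B\big)\le
2\rho\Big(\PP[X<T]+\frac1{\log N}\Big).
\]
The elements of $S$ may be taken larger than any given number.
\end{lem}

\begin{proof}
Let $Q$ be the product of all the primes in the blocks $P_i$ with
$i\in I$. Let $E_i(r)$ be the sum of $1/v$ over the products $v$ of $r$
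distinct primes of $P_i$. Then $(r+1)E_i(r+1)\le\sigma_iE_i(r)$, so
\begin{equation}\label{eq:sym}
E_i(r_i+j)\le(2/r_i)^jE_i(r_i)\qquad(j\ge0).
\end{equation}

Consider the divisors $u$ of $Q$ having exactly $r_i$ prime factors in
each $P_i$. They satisfy $\log u\le\sum_{i\in I}r_ie^{i+1}\le\log N$, and
the sum of their reciprocals is $Z=\prod_{i\in I}E_i(r_i)$. By the
pigeonhole principle there is a $Y$ such that the set $\mathcal U$ of
these divisors lying in $[Y,2Y)$ satisfies
\begin{equation}\label{eq:dyadic}
\frac{|\mathcal U|}Y\ge\sum_{u\in\mathcal U}\frac1u\ge\frac Z{2\log N}.
\end{equation}
Let $S_0=\{Q/u:u\in\mathcal U\}$. Note that $1\le|S_0|\le N$.

For a residue $t$ modulo $Q$, let $r_i+j_i(t)$ be the number of primes of
$P_i$ dividing $t$. Call $t$ \emph{crowded} if $j_i(t)\ge0$ for all
$i\in I$ and
\[
\sum_{i\in I}j_i(t)\log(r_i/4)\ge T.
\]
By \eqref{eq:sym}, if $(j_i)$ is the vector of a crowded residue, then
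the number of residues with this vector is at most
\[
Q\prod_{i\in I}E_i(r_i+j_i)\le QZ\prod_{i\in I}(2/r_i)^{j_i}
\le QZe^{-T}\prod_{i\in I}2^{-j_i}.
\]
So there are at most $2^\lambda QZe^{-T}$ crowded residues. Let $B_0$ be
the union of the arcs of radius $2\delta Y/Q$ about the points $t/Q$ with
$t$ crowded. By \eqref{eq:dyadic},
\[
\mu(B_0)\le4\cdot2^\lambda\delta YZe^{-T}
\le8\cdot2^\lambda(\log N)e^{-T}\delta|S_0|.
\]

Now let $n=Q/u\in S_0$. The set $\{x:\|nx\|<\rho\}$ consists of $n$ arcs
of radius $\rho u/Q\le2\delta Y/Q$, centered at the points $au/Q$ with
$a$ modulo $n$. Such an arc lies in $B_0$ whenever $au$ is crowded. The
number $j_i(au)$ counts the primes $p\in P_i$ with $p\nmid u$ and
$p\mid a$. Hence, for uniform $a$, the sum $\sum_ij_i(au)\log(r_i/4)$ is
distributed as $X$ with the terms $p\mid u$ omitted. Omitting them
changes $X$ with probability at most
\[
\sum_{p\mid u}\frac1p\le\frac{\log u}{(\log N)^2}\le\frac1{\log N}.
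\]
This proves the second inequality of the lemma for $S_0$ and $B_0$.

For a positive integer $D$, the map $x\mapsto Dx$ preserves $\mu$. So the
same inequality holds for the dilate $DS_0$ and the set
$\{x:Dx\in B_0\}$, whose measure is $\mu(B_0)$. Choose
$\lceil N/|S_0|\rceil\le2N/|S_0|$ disjoint dilates, with elements as
large as we please. Let $S$ consist of $N$ elements of their union, and
let $B$ be the union of the corresponding preimages of $B_0$. The bound
on $\mu(B)$ follows because $16\cdot2^\lambda\le\log N$.
\end{proof}

\section*{Proof of the Main Theorem}

The first part of the theorem follows from Lemma \ref{lem:mean} by taking
$T$ halfway between $\frac12\lambda^2$ and $\log\Psi(N)$.

\begin{proof}
(Theorem \ref{thm:main}, part (1)) Write $\Psi=\Psi(N)$, and put
\[
\Delta=\tfrac12\big(\log\Psi-\tfrac12\lambda^2\big),\qquad
T=\tfrac12\lambda^2+\Delta=\log\Psi-\Delta.
\]
By hypothesis $\Delta\ge\frac12\lambda^{3/2}\log\lambda$. Lemmas
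\ref{lem:tail} and \ref{lem:mean} give
\begin{align*}
\int_0^1\Big|\frac{R(N,x)}\Psi-1\Big|\,dx
&\ll\exp(-c\Delta\lambda^{-3/2}\log\lambda)+\exp(33\lambda-\Delta/2)\\
&\ll\exp(-c\Delta\lambda^{-3/2}\log\lambda).
\end{align*}
If $\log\Psi\le\lambda^2$, then
\[
\Delta\lambda^{-3/2}\log\lambda\ge\tfrac12(\log\lambda)^2
\ge\tfrac18(\log\log\Psi)^2.
\]
If $\log\Psi>\lambda^2$, then $\Delta\ge\frac14\log\Psi$, and so
$\Delta\lambda^{-3/2}\ge\frac14(\log\Psi)^{1/4}$. In both cases,
\begin{equation}\label{eq:error}
\int_0^1\Big|\frac{R(N,x)}{\Psi(N)}-1\Big|\,dx
\ll\exp\big(-c(\log\log\Psi(N))^2\big).
\end{equation}

Let $N_j$ be the least $N$ with $\Psi(N)\ge e^{\sqrt j}$. The increments
of $\Psi$ are at most $1$, so $\Psi(N_{j+1})/\Psi(N_j)\to1$. Along this
sequence the right side of \eqref{eq:error} is
$O(\exp(-c(\log j)^2))$, which is summable. Hence
$R(N_j,x)\sim\Psi(N_j)$ for almost all $x$. Since $R(N,x)$ and $\Psi(N)$
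are nondecreasing in $N$, the same holds along all $N$.
\end{proof}

For the other two parts we place the sets of Lemma \ref{lem:sets} one
after another.

\begin{proof}
(Theorem \ref{thm:main}, parts (2) and (3)) We may assume $A\ge0$. Fix a
large $j_0$, and set $n_k=k$ for $k\le2^{j_0}$. For each $j\ge j_0$,
apply Lemma \ref{lem:sets} with $N=2^j$, $\delta=\psi(N)>0$, and
\[
T=\begin{cases}
\frac12\lambda^2+(A+1)\lambda^{3/2}&\text{in part (2),}\\[2pt]
\frac12\lambda^2-\frac12\lambda^{3/2}\log\lambda&\text{in part (3).}
\end{cases}
\]
Call the resulting sets $S_j$ and $B_j$, where the elements of $S_j$ are
taken larger than all terms chosen so far. List $S_j$ in increasing order
as the terms $n_k$ with $2^j<k\le2^{j+1}$.

Since $\psi$ is nonincreasing, $\delta N\le\Psi(N)$. Also
$\lambda=\log j+O(1)$. Thus in both parts,
\[
\mu(B_j)\le\exp(2\lambda-\lambda^{3/2})\le j^{-2}.
\]
By the Borel--Cantelli lemma, almost every $x$ lies in only finitely many
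$B_j$. For $2^j<k\le2^{j+1}$, let
\[
H_k=\{x:\|n_kx\|<\psi(k)\}\setminus B_j,
\]
and let $R^*(M,x)$ be the number of $k$ with $2^{j_0}<k\le M$ and
$x\in H_k$. Then $R(M,x)=R^*(M,x)+O_x(1)$ for almost all $x$.

In part (2), Lemma \ref{lem:sets} and \eqref{eq:clt} give
$\mu(H_k)\le2(1-\eta)\psi(k)$, where $\eta>0$ depends only on $A$. By
Fatou's lemma,
\[
\int_0^1\liminf_{M\to\infty}\frac{R(M,x)}{\Psi(M)}\,dx\le1-\eta,
\]
so the counting formula fails.

In part (3), Lemmas \ref{lem:tail} and \ref{lem:sets} give
$\mu(H_k)\ll\psi(k)\exp(-c(\log\lambda)^2)$, where
$\lambda=\lambda(2^j)$. As $j_0$ is large, we have
$1\le\log\Psi(k-1)\le\log\Psi(k)\le\lambda^2$. Therefore
\[
\sum_{k>2^{j_0}}\frac{\mu(H_k)}{\Psi(k)}
\ll\sum_{k>2^{j_0}}\frac{\Psi(k)-\Psi(k-1)}{\Psi(k)}
e^{-c(\log\log\Psi(k))^2}
\le\int_e^\infty e^{-c(\log\log y)^2}\frac{dy}y<\infty.
\]
So for almost all $x$, the sum of $1/\Psi(k)$ over those $k$ with
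$x\in H_k$ converges. Kronecker's lemma now gives
$R^*(M,x)=o(\Psi(M))$, and hence $R(M,x)=o(\Psi(M))$.
\end{proof}

\section*{Convergence in Mean}

The second-order terms in parts (1) and (2) of Theorem \ref{thm:main}
differ by a factor of $\log\lambda$. If we ask for convergence in mean
over finite sets, the same lemmas give a condition that is both necessary
and sufficient. For $0<L\le N$, let
\[
\mathcal E(N,L)=\sup_{|S|=N}\frac1L\int_0^1
\Big|\#\Big\{n\in S:\|nx\|<\frac L{2N}\Big\}-L\Big|\,dx,
\]
where $S$ runs over sets of positive integers.

\begin{prop}
Let $L=L(N)\in(0,N]$. Then $\mathcal E(N,L)\to0$ as $N\to\infty$ if and
only if
\[
\frac{\log L-\frac12(\log\log N)^2}{(\log\log N)^{3/2}}\to+\infty.
\]
\end{prop}

\begin{proof}
Write $\log L=\frac12\lambda^2+t\lambda^{3/2}$. Suppose first that
$t\to+\infty$, and take $T=\frac12\lambda^2+\frac12t\lambda^{3/2}$. By
Chebyshev's inequality and the variance bound in Lemma \ref{lem:tail}, we
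have $\PP[W>T]\ll t^{-2}$. Lemma \ref{lem:mean} then gives
\[
\mathcal E(N,L)\ll\frac1t+\exp\big(33\lambda-\tfrac14t\lambda^{3/2}\big)
\to0.
\]

Suppose instead that $t\le A$ for infinitely many $N$, where $A\ge0$. For
these $N$, apply Lemma \ref{lem:sets} with $\delta=\rho=L/(2N)$ and
$T=\frac12\lambda^2+(A+1)\lambda^{3/2}$. Then
$\mu(B)\le\exp(2\lambda-\lambda^{3/2})\to0$. By \eqref{eq:clt}, the
integral over $B$ of the number of solutions is at least $\eta L$, where
$\eta>0$ depends only on $A$. Thus $\mathcal E(N,L)\ge\eta-\mu(B)$, which
does not tend to zero.
\end{proof}

\section*{Closing Remarks and Open Questions}

The threshold in Theorem \ref{thm:main} is far smaller than $\Gamma(N)$
because the largest GCD sums come from fractions in which very many
primes cancel. These fractions can dominate the variance while
contributing almost nothing to the mean. One may ask whether a similar
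truncation helps in other metric problems that lead to GCD sums with
exponent $\frac12$. It would also be good to close the gap between parts
(1) and (2), perhaps by an integral test.

We have not treated the inhomogeneous inequality
$\|n_kx+\beta_k\|<\psi(k)$ considered in \cite{Harman}. Parts (2) and (3)
show that a growth condition valid for all shifts cannot be weaker than
ours. Our proof of part (1), however, uses that two fractions $a/m$ and
$b/n$ coincide only when $m/\gcd(m,n)$ divides $a$. With shifts, the
relevant residue class of $a$ depends on the pair $(m,n)$, and there is
no evident set of numerators to discard. We expect that shifts cannot
make the overlaps much worse.

\begin{conjecture}
There is a constant $C$ with the following property. If
$\Psi(N)\ge\exp(C(\log\log N)^2)$ for all large $N$, then for all
distinct positive integers $n_k$ and all real $\beta_k$, the number of
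$k\le N$ with $\|n_kx+\beta_k\|<\psi(k)$ is asymptotic to $\Psi(N)$ for
almost all $x$.
\end{conjecture}

\end{document}
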